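# The tree packing conjecture when almost all of the trees are arbitrary

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gyárfás conjectured in 1976 that $K_n$ decomposes into any trees $T_1,\dots,T_n$ with $|T_i|=i$. The general results that give a full decomposition bound the degrees of every tree, while those without a degree bound pack only part of the sequence. We show that there is $c>0$ such that, for each $\varepsilon>0$ and all large $n$, the conjecture holds whenever $\varepsilon n$ of the $cn$ largest trees each have at least $\varepsilon n$ non-leaves or maximum degree at most $n/\log^9 n$. The other trees are arbitrary. In particular, the largest trees may include stars.

## 1 Introduction

Graphs $F_1,\dots,F_r$ *pack* into $G$ if they have pairwise edge-disjoint copies in $G$, and they *decompose* $G$ if these copies can be chosen to use every edge. The study of tree decompositions of complete graphs has been guided by two conjectures. Ringel's conjecture is now a theorem for large $n$ [16, 19]. The other is due to Gyárfás (see [13]).

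**Conjecture 1.1 (The tree packing conjecture).** Any trees $T_1,\dots,T_n$ with $|T_i|=i$ decompose $K_n$.

Gyárfás and Lehel [13] proved this when every tree is a star or a path, and Zaks and Liu [21] gave another proof. For trees of bounded degree, Böttcher, Hladký, Piguet and Taraz [6] proved an approximate version, and Joos, Kim, Kühn and Osthus [15] proved the conjecture for large $n$. Ferber and Samotij [11] obtained an approximate version for maximum degree $O(n/\log n)$. Building on [2], Allen, Böttcher, Clemens, Hladký, Piguet and Taraz [1] proved the conjecture for large $n$ when every tree has maximum degree at most a small multiple of $n/\log n$.

Less is known without a degree bound. Bollobás [4] packed the smallest $n/\sqrt2$ trees. He also showed that the Erdős–Sós conjecture, which has since been proved (see [20]), improves this to $\sqrt3n/2$. At the other end of the sequence, Janzer and Montgomery [14] packed a linear number of the largest trees. A preprint [8] claims an algebraic proof of Conjecture 1.1. Later work continues to treat the conjecture as open [9], and we do not use that preprint.

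We obtain a full decomposition while restricting only an arbitrarily small proportion of the trees.

**Theorem 1.2.** There is $c>0$ such that the following holds for every $\varepsilon>0$ and all sufficiently large $n$. Let $T_1,\dots,T_n$ be trees with $|T_i|=i$. Suppose that the $cn$ largest trees have, in total, at least $\varepsilon n^2$ edges whose two ends both have degree at most $n/\log^9n$. Then $T_1,\dots,T_n$ decompose $K_n$.

A tree with $r$ non-leaves has at least $r-4\log^9n$ such edges, as one sees by rooting it and choosing one child of each non-leaf. This gives the following.

**Corollary 1.3.** For each $\varepsilon>0$ and all large $n$, Conjecture 1.1 holds if at least $\varepsilon n$ of the $cn$ largest trees each have at least $\varepsilon n$ non-leaves or maximum degree at most $n/\log^9n$.

For example, the conjecture holds for large $n$ if every thousandth tree is a path, whatever the other trees are. Taking the largest $\varepsilon n$ trees to be paths gives the approximate version without a degree bound that was suggested in [14].

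Theorem 1.2 does not settle Conjecture 1.1. It shows that, in any large counterexample, almost all of the $cn$ largest trees are unions of polylogarithmically many stars, up to $o(n)$ edges. Removing the hypothesis altogether would require settling every small case, since appending stars to a counterexample gives counterexamples of all larger orders.

## 2 Proof sketch

Think of the edges of $K_n$ as the points $(t,t')$ of a triangle $0\le t<t'\le n$. A star can remove a short side of this triangle and a path can remove its long side, in each case leaving a smaller triangle. This is a continuous relative of the packings of stars and paths in [13, 21]. We give each tree a few special vertices, its *hubs*. Edges at hubs behave like those of a star, and the other edges like those of a path. Moving the sides of the triangle inwards at the corresponding speeds gives a fractional decomposition, which we call the *sweep*.

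The sweep has no room for error, because the centre of a large star needs nearly all of its edges. We find room in the trees that are far from stars. The $j$th largest of these may omit $j-1$ vertices besides the centres of larger stars, and the sweep forces it to omit only about half that many. Spreading the other omissions evenly leaves some spare capacity at every remaining vertex. The trees provided by the hypothesis can then correct all small errors exactly.

The very largest trees provide too little room for this, and we pack them using the work of Janzer and Montgomery [14]. The edges that they use disturb the next trees by amounts comparable to the room which those trees have. Much of the care in Sections 5 and 6 goes into this transition.

We round the fractional decomposition by a version of Rödl's nibble, leaving a graph of small maximum degree. An absorber then covers that graph. It uses either leaves and an orientation argument, as in [2], or bare paths. For bare paths we use two ideas from [1]: leaves can correct parities, and short paths between paired vertices can be encoded by triangles.

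**Paper outline.** Section 3 contains preliminaries. In Section 4 we prove Theorem 1.2 from four key lemmas, which are proved in Sections 5 to 8.

## 3 Preliminaries

### 3.1 Notation

We write $x\ll y$ if $x$ is sufficiently small in terms of $y$, and choose constants in hierarchies from right to left. We omit inessential rounding. An event holds *whp* if it has probability $1-n^{-\omega(1)}$. A path in a tree is *bare* if its internal vertices have degree 2. Throughout, $D=\log^4n$.

### 3.2 Hubs and weightings

**Lemma 3.1.** Let $n$ be large. Every tree with between 3 and $n$ vertices has a root and a set of at most $D^2$ non-leaves, called *hubs*, which contains the root and has the following properties.

1. Each component left after deleting the hubs, called a *chunk*, has at most $n/D$ vertices and at most one hub child.
2. No non-hub has two hub neighbours, and at least two leaves have hub parents.
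3. Call a non-hub parent of a hub an *exit*. There are at most $n/\log n$ pairs $(y,z)$ such that $y$ is an exit and $z$ is a descendant of $y$ at distance at most $\log^2n$.

*Proof.* Take a non-leaf root, the parents of two leaves, and at most $D$ non-leaves whose deletion leaves components of order at most $n/D$. Close this set under lowest common ancestors. It now has $O(D)$ vertices and satisfies (1).

While (3) fails, add all exits. This preserves closure and does not increase the number of exits. Each vertex has at most $\log^2n+1$ ancestors within the given distance, so there are $O(\log^3n)$ rounds. Finally, add each exit whose parent is a hub. This creates no new exit. ∎

A *stem* is a non-hub child of a hub, and an *inner edge* is an edge inside a chunk. For a hub $h$, let $d_h$ be its number of stems and $e_h$ the number of inner edges in their chunks. The number of non-hubs of $T$ is $N_T=\sum_h(d_h+e_h)$. Once a hub has been placed, we also write $h$ for its position.

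Suppose that the hubs of $T$ are placed in a graph $G$. A *weighting* of $T$ consists of:

- a probability distribution $p_y$ on $V(G)$ for each non-hub $y$, supported on $N_G(h)$ if $y$ is a stem of $h$;
- a coupling $p_{yz}$ of $p_y$ and $p_z$, supported on edges of $G$, for each inner edge $yz$.

Its *occupancy* at $u$ is $\sum_yp_y(u)$. Its *load* on an edge is the expected number of inner edges and hub–stem edges mapped there. Loads of different trees are added. A weighting is *$K$-bounded* if always
$$p_y(u)\le K/n\qquad\text{and}\qquad p_{yz}(u,v)\le K\min\{p_y(u),p_z(v)\}/n.$$

### 3.3 Tools

Part (a) of the next lemma follows from Freedman's inequality [12], and part (b) from the inequality for self-bounding functions in [7]. We also use the standard bounds for sampling without replacement.

**Lemma 3.2.** Let $0<t\le M$. Each of the following events has probability at most $2\exp(-t^2/4bM)$.

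(a) For adapted random variables $X_i\in[0,b]$, the sum of their conditional expectations is at most $M$ and differs from $\sum X_i$ by at least $t$.

(b) For independent random subsets of a set with nonnegative weights, each of weight at most $b$, whose union has expected weight at most $M$, the weight of the union differs from its expectation by at least $t$.

In particular, if $b=O(M/D)$ then whp the deviation is $o(M)$.

**Theorem 3.3** ([5])**.** A bipartite multigraph has a proper edge colouring from any lists in which each edge $uv$ has at least $\max\{d(u),d(v)\}$ colours.

**Theorem 3.4** ([3, 10])**.** For large $s$, an $s$-vertex graph with minimum degree at least $0.95s$, all degrees even and size divisible by 3 decomposes into triangles.

**Lemma 3.5** ([17])**.** A tree with $s$ vertices and $\ell$ leaves has at least $s/(r+1)-2\ell$ vertex-disjoint bare paths of length $r$.

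We freely use Hall's theorem, the max-flow min-cut theorem and the integrality of the bipartite matching polytope [18].

## 4 Proof of Theorem 1.2 using the key lemmas

### 4.1 Initial setup

Let $c$ be a small absolute constant, as required in Section 5. In each tree, all but $n/\log n$ of the edges counted in Theorem 1.2 are inner. After decreasing $\varepsilon$, we may therefore assume that at least $\varepsilon n$ of the $cn$ largest trees have at least $\varepsilon n$ inner edges. Call these trees *light*. Choose
$$\tfrac1n\ll\zeta\ll\tau\ll\sigma\ll\rho\ll\xi\ll\eta_0\ll\eta\ll\gamma\ll\delta\ll\kappa\ll\lambda\ll\mu\ll\nu\ll\varepsilon\ll c.$$

A tree $T$ is *deep* if $e(T)-\Delta(T)\ge\lambda n$. Light trees are deep. Let $P_1,\dots,P_k$ be the $k=\kappa n$ largest deep trees, in decreasing order. The other trees larger than $P_k$ are the *near-stars*.

Each near-star $S_w$ will have its vertex of maximum degree at its own *centre* $w$. Let $W$ be the set of centres, with those of larger trees placed *above* those of smaller trees. Let $X=V(K_n)\setminus W$ and $m=|X|$, and regard $X$ as lying below $W$. Let $W^j$ be the set of centres of near-stars smaller than $P_j$, and let $k_w$ be the number of deep trees larger than $S_w$. Then $|W|\le cn$, and
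$$|P_j|=|X\cup W^j|-(j-1),\qquad e(S_w)=\#\{\text{vertices below }w\}-k_w.\tag{1}$$

By averaging, choose $k_0\in[\eta_0n,2\eta_0n]$ so that at most $\xi n/\eta_0$ centres satisfy $k_0\le k_w<k_0+\xi n$. Put
$$W_0=\{w:k_w<k_0+\xi n\},\qquad W_1=W\setminus W_0,\qquad V^*=X\cup W_1.$$
Call $P_j$ *lean* if it has fewer than $\lambda n/10$ inner edges. Let $J_0$ be the set of $j\in(k_0,\eta n]$ for which $P_j$ is lean, and let $J=(k_0,k]\setminus J_0$.

Among the light trees that have at least $\varepsilon n/2$ larger light trees, choose disjoint families $\mathcal D$ and $\mathcal A$ of sizes $\varepsilon^3n$ and $\rho n$. These trees have at most $m-\varepsilon n/2$ vertices. The trees $T_i\notin\mathcal A$ with $\mu n<i\le m-k$ are the *later trees*. A later tree is *tiny* if $i\le4\nu n$, and *ordinary* if it is neither tiny nor in $\mathcal D$.

### 4.2 Three of the key lemmas

The first key lemma starts the packing.

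**Lemma 4.1.** There is a partition $X=X^*\cup U\cup U'\cup Y\cup Z$ with
$$|U|=\kappa n/\lambda^3,\qquad |U'|=\sqrt\kappa\, n,\qquad |Y|=\sqrt\mu\, n,\qquad |Z|\le\gamma n/2,$$
and a packing of the trees $P_j$ with $j\notin J$, the trees $T_1,\dots,T_{\mu n}$ and part of each near-star, whose union $H$ has the following properties.

- **A1** Every vertex has at least $\lambda n/6$ non-neighbours in $X^*$. Every vertex outside $Z$ has at most $\gamma n$ neighbours in $X^*$.
- **A2** Each vertex of $U$ has no neighbour in $W$, at most $k_0/100$ neighbours in $U\cup U'$, and degree at most $\sqrt{\eta_0}\,n+\sum_{j\in J_0}(1-(j/n)^2)$.
- **A3** Of the neighbours below any centre, at most $k_0$ lie in $W$ and at most $\eta n$ lie outside $Y$.
- **A4** The embedded vertices of $S_w$ other than $w$ are $H$-neighbours of $w$ in $Y$. Some centres are marked *odd*. The missing vertices of $S_w$ are $n_w$ leaves at $w$ and, if $w$ is odd, possibly one other leaf.
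- **A5** Write the number of unused edges going down from $w$ as $n_w+s_w+\mathbf 1[w\text{ odd}]$. Then $s_w=0$ for $w\in W_0$, while for $w\in W_1$,
$$|J\cap[k_w]|+\sum_{j\in J_0\cap[k_w]}(j/n)^2-o(n)\le s_w\le\kappa n.$$

The second gives the absorber. Let $G_1$ be the complement of $H$ on $V^*$.

**Lemma 4.2.** There are a graph $A\subseteq G_1$ and a set $O\subseteq V^*$ of even size with the following properties.

1. Every edge of $A$ meets $X^*$, and vertices outside $X^*$ have degree at most $\rho n$ in $A$. Every vertex of $X^*$ has at least $\varepsilon n/8$ neighbours in $X^*$ in $G_1-A$.
2. The number $m_A=\sum_{T\in\mathcal A}e(T)-e(A)$ equals $(1+o(1))\zeta n^2$.
3. Let $L\subseteq G_1-A$ have $m_A$ edges, maximum degree at most $5\zeta n$, and $O$ as its set of odd-degree vertices. Then $\mathcal A$ decomposes $A\cup L$.

The third turns weightings into a packing.

**Lemma 4.3.** Let $1/n\ll\zeta\ll\gamma\ll\lambda$. Let $G$ have at most $n$ vertices, partitioned into independent *cells* of size at most $n^{0.3}$. Suppose that the hubs of at most $n$ trees are placed in $G$, those of each tree at distinct vertices of one cell, with at most $4D^2$ hubs at any vertex. Assume the following.

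- Every vertex has at least $\lambda n/8$ neighbours in a set $X^*$. A vertex which lies in $X^*$ or carries a hub has at most $3\gamma n$ non-neighbours in $X^*$.
- Each tree $T$ has a set $\mathrm{Forb}(T)$, consisting of its cell and at most four other vertices. No vertex lies in more than $\sqrt n$ of these sets.
- The trees have $\zeta^{-1}$-bounded weightings with all occupancies at most $1-\zeta$ and total load exactly $1-\zeta$ on every edge.

Then the non-hubs of each $T$ can be embedded outside $\mathrm{Forb}(T)$ so that all tree edges not joining two hubs go to distinct edges of $G$, and the unused edges form a graph of maximum degree at most $2\zeta n$.

Apply Lemmas 4.1 and 4.2, and regard the edges of $A$ as used. Move all vertices of $A$-degree above $\gamma n$ from $X^*$ to $Z$. Then $|Z|\le\gamma n$. Let $\alpha(u)$ be the proportion of $X^*$ joined to $u$ by unused edges. We have $\alpha(u)\ge\lambda/7$ for all $u$, and $\alpha(u)\ge1-2.5\gamma$ for $u\notin Z$.

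### 4.3 Placing the hubs

Partition $(\mu n,m-k]$ into intervals with integer ends and lengths between $\delta n$ and $2\delta n$, with $4\nu n$ as one of the ends. The *type* of a later tree records the interval containing its order and whether it is tiny, ordinary or in $\mathcal D$. In each later tree choose two *special* leaves with hub parents.

The *label* of a hub $h$ of a later tree $T$ records the type of $T$, the number of special leaves at $h$, and the values $d_h/N_T$ and $e_h/N_T$ rounded to multiples of $D^{-3}$. There are at most $D^7$ labels. Group the tiny trees in fours. A *bin* is the multiset of labels of one such group, or of one non-tiny later tree. There are at most $m-2\nu n$ bins.

Split the bins into batches of about $q=n^{1/4}$. In each batch, duplicate each bin independently with probability $\sqrt\gamma$, and add $q^{2/3}$ empty bins. Choose a random set $F\subseteq X^*$ of size $\nu n$, and map all bins into $X^*\setminus F$ by a uniformly random injection. The image of a batch is a cell. Each entry of a bin is a *socket* for a hub with that label.

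Call a label *common* in a batch if at least $\sqrt q$ hubs of its trees have that label. Whp, each common label has between $1+\sqrt\gamma/2$ and $1+2\sqrt\gamma$ sockets per hub. Also whp, each vertex $u$ has unused edges to a proportion $\alpha(u)+o(1)$ of these sockets, of the empty bins in each batch, and of $F$.

Place the hubs tree by tree, parents first, embedding the edges between hubs on unused edges. A hub with a common label takes a free socket of its batch with that label. Any other hub takes an unused empty bin of its batch. This is always possible: the position of the parent excludes at most a proportion $3\gamma$ of the candidates, and earlier choices exclude only polylogarithmically many further free ones. We obtain the following.

- **B1** The labels at any vertex are contained in a single bin.
- **B2** For each vertex $u$ and each label, used $r$ times say, the number of hubs with this label joined to $u$ by unused edges is $(\alpha(u)\pm\gamma^{1/3})r\pm n^{0.99}$.

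Next split $U$ randomly into cells of size about $q$, and share the trees $P_j$, $j\in J$, equally between them. Each cell receives at most $2\lambda^3q$ trees, and by A2 each of its vertices has unused edges to $99\%$ of it. Use half of the cell for hubs with $d_h\ge\lambda^2n$, and half for the other hubs. The same greedy placement gives the following.

- **B3** Each vertex of $U$ carries either a single hub, or at most $D^2$ hubs with $\sum d_h\le2\lambda^2n$.

Every remaining vertex of $V^*$ forms a cell by itself.

### 4.4 Using the special leaves

Take a spanning tree $\Gamma$ on $V^*$ with maximum degree at most 3 in which the vertices of $Z$ are leaves. Consider its edges $uu'$ in turn, starting with those meeting $Z$. For each, choose a new special leaf whose parent is at a vertex $v$ with $vu$ and $vu'$ unused, and set both edges aside. We call this a *switch*. We require $u$ and $u'$ to lie outside the cell of $v$, and the two switches of any tree to have disjoint pairs. Let $\mathrm{Forb}(T)$ consist of these pairs and the cell of $T$.

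There are at least $1.9n$ special leaves, with at most eight at any vertex. By B2, at least $\lambda n/10$ are suitable for an edge meeting $Z$, and all but $\gamma^{1/4}n$ are suitable for any other edge. So these choices can be made.

For each odd centre $w$, choose another special leaf whose parent is at a vertex $v$ with $vw$ unused, and embed this leaf at $w$. If $S_w$ has an extra missing leaf, embed it at $v$, having chosen $v$ so that the required edge is also unused. By B2, only $O(cn)$ special leaves are unsuitable.

By A4 and A5, we can now complete the near-stars centred in $W_0$, using all remaining edges at $W_0$.

Let $G$ be the graph of unused edges between distinct cells of $V^*$, not counting the switch edges. The *remaining trees* are the later trees with the chosen special leaves deleted, the trees $P_j$ with $j\in J$, and a star with $n_w$ leaves and single hub $w$ for each $w\in W_1$. The original trees have $\binom n2$ edges in total. Hence, summing over the remaining trees,
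$$\sum_TN_T=e(G)-m_A+o(n^2)=(1-\zeta')e(G)\quad\text{for some }\zeta'\in[\zeta,2.2\zeta].\tag{2}$$

### 4.5 Completing the decomposition

The last key lemma gives the fractional decomposition.

**Lemma 4.4.** The remaining trees have $(1/\zeta')$-bounded weightings in $G$ with all occupancies at most $1-\zeta'$ and total load exactly $1-\zeta'$ on every edge.

Apply Lemma 4.3 with $\zeta'$ in place of $\zeta$. Embed each switch leaf using one of its two edges, and let $L$ be the graph of all edges that are neither in $A$ nor in an embedded tree. Then $e(L)=m_A$ and $\Delta(L)\le5\zeta n$, whichever edges are chosen.

Changing the switch for $uu'$ changes the parity of $d_L$ at exactly $u$ and $u'$. As $\Gamma$ is connected and $|O|$ is even, we can make $O$ the set of odd-degree vertices of $L$. Then $\mathcal A$ decomposes $A\cup L$, which proves Theorem 1.2. ∎

## 5 Packing the largest trees: proof of Lemma 4.1

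We use two results of Janzer and Montgomery. The first is the form of [14, Theorem 2.1] given by its proof. It follows from Definition 4.3 and Lemmas 4.4 and 4.5 there, by taking a shortest good sequence that includes all the given non-stars. The vertices in (3) come from the reserved sets $A_j$ with larger indices.

**Theorem 5.1** ([14])**.** Let $1/n\ll c\ll\lambda_0\ll1$. Consider at most $cn$ trees of orders $n,n-1,\dots$, each of which is a star or has at most $\lambda_0n$ leaves, and suppose that $s$ of them are stars. The non-stars pack into the complete graph on $v_1,\dots,v_n$ so that, in their union:

1. for $i\le s$, the number of neighbours of $v_i$ with larger index is at most the number of non-stars larger than the $i$th largest star;
2. all degrees are at most $n/10$;
3. some $cn$ vertices outside $\{v_1,\dots,v_s\}$ have no neighbour in that set.

**Lemma 5.2** ([14, Lemma 5.1])**.** Let $1/s\ll c\ll\lambda_0$. Let $G$ be an $s$-vertex graph with minimum degree at least $s/10$, at most $2cs^2$ non-edges, and a vertex of degree $s-1$. Every $s$-vertex tree with at least $\lambda_0s$ leaves embeds in $G$ so that each vertex of degree at most $0.99s$ is a leaf.

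In this section $H$ is the graph of edges used so far. The *down-degree* of a centre is its number of $H$-neighbours below it.

### 5.1 The first $k_0$ deep trees

This step adapts [14, Section 5]. List $P_1,\dots,P_{k_0}$ and the near-stars in decreasing order. Replace each near-star, and each listed $P_j$ with more than $\lambda_0n$ leaves, by a star. Enlarge the stars after $P_{k_0}$ to make the orders consecutive, and apply Theorem 5.1. The vertices $v_i$ that belong to near-stars form $W$. The one that belongs to a replaced tree $P_j$ is called $u_j$, and lies in $X$.

At least half of the vertices in Theorem 5.1(3) have degree at most $4k_0/c$. Choose $U$ and $U'$ randomly among these. Whp, each chosen vertex has at most $k_0/100$ neighbours in $U\cup U'$.

We embed the replaced trees $P_j$ in order. The *protected* vertices are those of $W\cup U\cup U'$ and the $u_i$ with $i>j$. We embed $P_j$ into $(X\cup W^j)\setminus N_H(u_j)$, using protected vertices only as leaves.

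Under this rule, an earlier replaced tree $P_i$ accounts for at most one edge at $u_j$. Indeed, either $u_iu_j$ was already used and $P_i$ avoids $u_j$, or $P_i$ uses at most one edge at $u_j$. With Theorem 5.1(1), it follows that $u_j$ has at most $j-1$ neighbours in $X\cup W^j$. Similarly, each centre $w$ has down-degree at most $\min\{k_w,k_0\}$.

By (1), we can therefore choose a set of $|P_j|$ vertices in $(X\cup W^j)\setminus N_H(u_j)$ which contains $u_j$ and all protected vertices available. There are two cases.

If some vertex of $P_j$ has at least $n/2$ leaf neighbours, place it at $u_j$ and call $u_j$ *saturated*. Embed all vertices except those leaves greedily on unprotected vertices of $H$-degree at most $n/100$, and then attach the leaves. Now $u_j$ is adjacent to every later $u_i$, so later replaced trees avoid it. As $P_j$ is deep, $u_j$ still has at least $\lambda n$ non-neighbours in $X$.

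Otherwise $\Delta(P_j)\le3n/4$. In the complement of $H$ on the chosen set, delete $n/20$ edges from each protected vertex to unprotected vertices other than $u_j$, and apply Lemma 5.2. Only vertices of $H$-degree at most $n/50$ become non-leaves. By induction, every unsaturated vertex therefore has $H$-degree at most $0.8n$ throughout, which verifies the minimum degree condition of that lemma.

### 5.2 The lean trees

We now embed the trees $P_j$, $j\in J_0$, in order, maintaining that every vertex has at least $\lambda n/5$ non-neighbours in $X$. Call a vertex of $X\setminus(U\cup U')$ *fresh* if it has $H$-degree at most $\gamma n$ when we start the current tree. All but $3\sqrt\kappa n$ vertices of $X$ are fresh.

As $P_j$ is lean and deep, its hubs can be split into two families, each with at least $\lambda n/2$ leaf children. Mark $\lambda n/4$ of these leaves in each family, and call the others *flexible*.

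Place the hubs, parents first, uniformly at random on admissible fresh vertices. Each conditional probability is at most $(1+\lambda^2)/m$. Call a vertex $u$ *poor* if, in both families, the parents of more than a proportion $1-\lambda^2$ of the flexible leaves lie in $N_H(u)$. Markov's inequality, applied to the product of the two proportions, gives
$$\mathbb P(u\text{ is poor})\le(1+5\lambda^2)\big(d_H(u,X)/m\big)^2.$$

The vertices with $d_H(u,X)\le\gamma n$ contribute at most $3\gamma j$ to $\sum_u(d_H(u,X)/m)^2$. The others lie in $X$ and number at most $\gamma n$. Since $H$ is a union of at most $j$ trees, their degrees into $X$ sum to at most $j(m+\gamma n)$. Each of these degrees is at most $(1-\lambda/5)m$. Hence some placement has at most $(1-\lambda/6)j$ poor vertices, and we fix one.

By (1), we must omit $j-1$ vertices of $X\cup W^j$. Choose them to include the unoccupied poor vertices, the set $W_0\cap W^j$, and a random set containing each vertex of $W^j\cup U$ independently with probability $(j/n)^2$. Whp there is room for this, as the last two sets have size at most $\xi n/\eta_0+2\kappa j$.

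Embed all remaining non-flexible vertices greedily on fresh vertices. Each has at most two previously embedded neighbours. Each flexible leaf can now use all but $\gamma n$ of the uncovered vertices, and each uncovered vertex can receive at least $\lambda^3n/4$ of these leaves. Hall's theorem completes the embedding.

A hub is non-adjacent in $P_j$ to the marked leaves of the other family, and vertices that are not fresh are used only as leaves. So the degree condition is maintained. Whp, the random omissions give A2, and give each $w\in W_1$ down-degree at most
$$k_0+\sum_{j\in J_0\cap[k_w]}\big(1-(j/n)^2\big)+o(n).\tag{3}$$

Let $Z$ be the set of vertices in $X$ of degree above $\gamma n$, and choose $Y$ at random in $X\setminus(U\cup U'\cup Z)$. Then A1 and A3 hold. All further edges used in this section lie inside $Y$ or between $Y$ and $W$, so A1–A3 will be preserved.

### 5.3 The near-stars and the smallest trees

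The *core* of $S_w$ is obtained by deleting the leaves at its centre. For $w\in W_0$, add to the core as many isolated dummy vertices as the amount by which $k_w$ exceeds the down-degree of $w$. Each core has at most $3\lambda n$ vertices. A core vertex is *loose* if it is neither the centre nor adjacent to it.

We embed each core in $\{w\}\cup(Y\setminus N_H(w))$, and use $T_1,\dots,T_{\mu n}$ to cover the edges from $w$ to the loose vertices. For an odd centre, one loose leaf or dummy vertex is left out. By (1) and (3), this gives A4 and A5.

Split $Y$ into halves $Y_1$ and $Y_2$, and put $\ell=\mu n/100$. By Lemma 3.5, there are $\mu n/4$ of these small trees which either all have $\ell$ leaves whose parents form an independent set, or all have $\ell$ disjoint bare paths of length 6. Reserve these leaves, or the interiors of these paths.

Embed the rest of the small trees greedily. Parents of reserved leaves go to vertices of $Y_1$ carrying fewer than $\ell$ reserved leaves, and all other vertices go to $Y_2$. We avoid any vertex that already has $\mu^{3/4}n$ edges of small trees. There are $O(\mu^{5/4}n)$ such vertices, so the greedy embedding succeeds. It uses no edge inside $Y_1$.

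Now embed the cores greedily, with all non-centres in $Y_1$, avoiding vertices that have received $\sqrt\lambda n$ edges from the cores or to their centres. Only $O(\sqrt\lambda n)$ vertices are forbidden at each step.

If leaves were reserved, place each loose vertex at the parent of an unused reserved leaf whose tree does not yet contain $w$, and embed that leaf at $w$. Of the $\ell\mu n/4$ reserved leaves, only $O(\lambda n^2+\sqrt\lambda n\ell)$ are unavailable. No centre is odd in this case.

If paths were reserved, call $w$ odd when its core has an odd number of loose vertices. Pair up the embedded loose vertices of each core. For each pair $y,y'$, choose an unused reserved path in a tree avoiding $y$, $w$ and $y'$. At most $O(\sqrt\lambda n+\lambda n/\mu)$ trees are unavailable. Embed this path with $ywy'$ in the middle, using two further vertices of $Y_2$.

Finally, embed the unused reserved leaves or paths greedily in $Y_2$. ∎

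## 6 The fractional decomposition: proof of Lemma 4.4

In this section, $C$ denotes constants depending only on $\nu$, and $K$ denotes constants depending only on $\lambda$. A change in the loads is *negligible* if it increases each load by $O(\delta^{1/3})$, and its absolute values sum to $O(\delta^{1/3}n)$ at each vertex.

### 6.1 The sweep

For $j\in J$, put $\omega_j=1-(j/n)^4$, and let $\varphi_j=\omega_j\sum_{h\in P_j}e_h/N_{P_j}$. For $v\in U$, let $a_v$ be the sum of $\omega_jd_h/N_{P_j}$ over the hubs $h\in P_j$ at $v$. Put $a_v=0$ elsewhere. By B3 and the definition of a deep tree, $a_v\le1-\lambda/2$.

Let $\Lambda=m-\sum_va_v$, and let $g_0$ be $\sum_j\varphi_j$ rounded up to a multiple of $\delta n$. Since $\sum a_v+\sum\varphi_j=\sum\omega_j$, we have
$$x_1:=\Lambda-g_0=m-k+\psi n,\qquad\text{where }\psi=\kappa^5/5+O(\delta).$$
The excess $\psi n$ is the room described in Section 2.

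**Sharing out the sizes.** Each later tree, and each tree in $\mathcal A$, receives a function $f_T\ge0$ on $[0,x_1]$. We call $\int f_T$ its *mass* and $\int xf_T(x)\,dx$ its *size*. Let $x_T$ be the midpoint of the interval containing $|T|$. Let $u_T$ be the uniform probability density on that interval shifted by $\psi n$. Set
$$f_T=\frac{x_T}{x_T+\psi n}\,u_T\qquad(T\text{ ordinary or in }\mathcal A),$$
$$f_T=\frac{x_T-r}{x_T+\psi n}\,u_T+\frac{\mathbf 1_{[x_0,(4\nu+\psi)n]}}{|\mathcal D|}\qquad(T\in\mathcal D).$$
Share what remains of the constant function 1 on $[(4\nu+\psi)n,x_1]$ among the tiny trees, in proportion to $x_T$.

Choose $r$, and then $x_0$, so that every $f_T$ has size $x_T$. This gives
$$r|\mathcal D|=(8\nu^2-\mu^2/2+O(\psi))n^2,\qquad x_0^2=(\mu^2+O(\psi))n^2.$$
The functions $f_T$ sum to 1 on $[x_0,x_1]$. Ordinary trees have mass at most $1-\psi/2$, tiny trees have mass $O(\nu)$, and trees in $\mathcal D$ have mass at most $1+5\nu/\varepsilon^3$.

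Write $f_T=f_T^++f_T^-$, where $f_T^-$ is half of the first term above if $T\in\mathcal D$, and zero otherwise.

**Moving the sides.** For a hub $h$ of a later tree $T$, put $\theta_h=(1-\delta)d_h/N_T$ and $\theta_T=\sum_{h\in T}\theta_h$. For $T\in\mathcal A$, put $\theta_T=0$. Let $\theta^\pm=\sum_T\theta_Tf_T^\pm$ on $[x_0,x_1]$, and let $\theta^+=1$ and $\theta^-=0$ on $[0,x_0)$. Define
$$a(x)=\Lambda-\int_x^{x_1}\theta^+,\qquad b(x)=\int_x^{x_1}\theta^-,\qquad g(x)=a(x)-b(x)-x.$$
Thus $g(x_1)=g_0$, and $-g'=1-\theta^+-\theta^-\ge\delta$ on $[x_0,x_1]$.

We share the *positions* $t\in[0,\Lambda]$ among the vertices of $X$, with $v$ receiving a proportion $\pi_v(t)$.

- For $x\ge x_0$, the position $a(x)$ is shared among the hubs in proportion to $\theta_hf_T^+(x)$, and $b(x)$ in proportion to $\theta_hf_T^-(x)$. A hub's share goes to its vertex.
- The positions in $[a(0),a(x_0)]$ are shared equally among $F$.
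- Let $\beta_v$ be $1-a_v$ minus the length that $v$ has received so far. The remaining interval $B=[b(0),a(0)]$ has length $\sum_v\beta_v$, and we put $\pi_v=\beta_v/|B|$ there.

By B1, every $\beta_v$ is at least $\psi/3$. Moreover, $\beta_v\ge\varepsilon/2$ if $v$ lies in $F$ or carries a hub of $\mathcal D$, while $\beta_v\ge\lambda/2$ on $U$ and $\beta_v=1$ on $U'\cup Y\cup Z$. Writing $\pi_v(I)=\int_I\pi_v$, we deduce that
$$\pi_v\big([0,a((4\nu+\psi)n)]\big)\le3\beta_v/\varepsilon.\tag{4}$$
The light trees larger than those of $\mathcal D$ ensure that $g(x)\ge\varepsilon^2n/10$ on the support of $u_T$, for each $T\in\mathcal D$. In particular, $|B|=g(0)\ge\varepsilon^2n/10$. Also $b(0)\le\varepsilon^3n$.

**Kernels.** The *image* of a measure on pairs $(t,t')$ is the function $M(u,v)=\int\pi_u(t)\pi_v(t')$, with one alteration. The contribution of $B\times B$, which is a multiple of $\beta_u\beta_v$, is multiplied by $1-\chi(u)\chi(v)$. Here $\chi=1$ on $U\cup Y$, $\chi$ is constant on $F$, $\chi=0$ elsewhere, and $\sum_v\chi(v)\beta_v=0$. This preserves both marginals and makes $M$ vanish on $(U\cup Y)^2$. On $F$ we have $|\chi|\le C\sqrt\mu$.

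Let $M_T$ be the image of the measure that gives weight $f_T^+(x)\,dt\,dx$ to $(t,t+g(x))$, and weight $f_T^-(x)\,dt\,dx$ to its reverse, for $b(x)\le t\le b(x)+x$.

- **C1** $M_T$ has total mass $x_T$, marginals at most $1-\psi/2$, and entries at most $C/(\delta^2n)$.
- **C2** For $T\in\mathcal D$, the marginals are at most $1-1/C$, and $M_T(u,v)\ge\beta_u\beta_v/(Cn)$ unless $u,v\in U\cup Y$.

The bound on the entries follows from $f_T\le C/(\delta n)$ and $|g'|\ge\delta$. Each marginal is at most the mass of $f_T$, which proves C1 for $T\notin\mathcal D$.

Let $T\in\mathcal D$. In the first term of $f_T$, each coordinate avoids $[b(0),\varepsilon^2n/10]\subseteq B$ at least half of the time. This term therefore contributes at most $(1-r/n)(1-\varepsilon^2\beta_v/30)$ to each marginal at $v$. By (4), the second term contributes $O(\nu\beta_v/\varepsilon^4)$. This gives the upper bound in C2. For the lower bound, note that when $2\nu n\le x\le4\nu n$, both coordinates lie in $B$ for a set of $t$ of length $g(0)-g(x)\ge\varepsilon\nu n$.

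For $j\in J$, put $\Sigma_j=\sum_{i\in J,\,i<j}\varphi_i$, and let $z_j$ be $\Sigma_j$ rounded down to a multiple of $\delta n$. Choose $z$ uniformly in $[z_j,z_j+\delta n]$. Let $M_j$ be the expected image of length measure $dt$ on the pairs $(t+z,t)$ with $0\le t\le\Lambda-z$. Its entries are at most $2/(\delta n)$.

Write $\bar M(u,v)=M(u,v)+M(v,u)$, and let $M_h=M_T$ for $h\in T$. For $u,v\in X$, define the *model load*
$$\begin{aligned}\ell_0(uv)={}&a_u+a_v-a_ua_v+\sum_{j\in J}\varphi_j\bar M_j(u,v)+\sum_{T\text{ later}}(1-\theta_T)\bar M_T(u,v)\\&+\sum_{\text{later }h\text{ at }u}\theta_hM_h(v,X)+\sum_{\text{later }h\text{ at }v}\theta_hM_h(u,X).\end{aligned}$$
Apart from a negligible change, we have
$$|\ell_0(uv)-1|\le C\sqrt\mu\,\beta_u\beta_v\qquad\text{unless }u,v\in U\cup Y.\tag{5}$$

To see this, integrate $\pi_u(t)\pi_v(t')+\pi_v(t)\pi_u(t')$ over $t<t'$, which gives $(1-a_u)(1-a_v)$. The band $t'-t\le g_0$ corresponds to the kernels $M_j$, up to a negligible rounding error. The rest is swept exactly once by the sides of the triangle
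$$t\ge b(x),\qquad t'\le a(x),\qquad t'-t\ge g(x)$$
as $x$ decreases from $x_1$ to 0. The long side gives the terms $(1-\theta_T)\bar M_T$, and the short sides give the hub terms. Omitting $\mathcal A$ is negligible. Omitting $x<x_0$ and introducing $\chi$ cause the error in (5).

### 6.2 The later trees

We weight all chunks of a hub $h\in T$ by one distribution $p_h$ on ordered edges. Vertices at even distance from their stem use the first coordinate, and the others use the second.

Start with $(1-\delta)M_T/\max\{x_T,N_T\}$. Delete each pair $(u,v)$ for which $uv\notin G$, or $hu\notin G$, or $uv$ joins $Z$ to $X\setminus X^*$. Divide the surviving entries with $u\in Z$ by $\alpha(u)$.

We check the effect of these operations. A vertex outside $Z$ loses $O(\gamma n)$ possible partners in $X^*\cup Z$. It may lose others in $U\cup U'\cup Y$, but outside $(U\cup Y)^2$, where $M_T$ vanishes, there are only $O(\gamma n)$ of these by the construction in Section 5. By C1 and B1, the effect on the loads away from $Z$ is negligible.

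Now let $u\in Z$. As a function of $v\in X^*$, the entry $M_T(u,v)$ is a sum of a multiple of $\beta_v$, a multiple of $\mathbf 1_F(v)$, and one term for each hub at $v$. The term for a hub $h'$ is at most $C\theta_{h'}/n$ and, up to rounding, depends only on its label. The same is true of its contribution to the multiple of $\beta_v$. Hence B2 and the choice of $F$ give
$$\alpha(u)^{-1}M_T(u,X^*\cap N_G(u))=M_T(u,X^*)\pm\gamma^{1/4}.$$
Similarly, for each $v\in X^*$, summing over the hubs of later trees,
$$\alpha(u)^{-1}\sum_{h:\,hu\in G}\frac{e_h}{N_T}M_h(u,v)=\sum_h\frac{e_h}{N_T}M_h(u,v)\pm\gamma^{1/4}.$$
Also $M_T(u,X\setminus X^*)\le C\sqrt\mu$. So on edges of $G$ from $Z$ to $X^*$, the loads agree with the model apart from a negligible change and a decrease of at most $C\sqrt\mu$.

Each resulting measure has mass between $1-O(\delta/\mu)$ and 1. Complete it to a distribution $p_h$ by adding a multiple of the uniform distribution on the allowed pairs in $X^*\times X^*$. This addition is negligible, as is the difference between $\theta_h$ and $d_h/N_T$. All occupancies are at most $1-\psi/3$, and those of $\mathcal D$ are at most $1-1/C$.

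### 6.3 The trees $P_j$ with $j\in J$

We treat these trees in order. Fix $j$, and put $N=N_{P_j}$, $R_j=W^j\cap W_1$ and $V_j=X\cup R_j$. Let $i_j=|J\cap[j-1]|$, so that $\Sigma_j\le i_j$.

Properly 2-colour the chunks. Call the vertices of the larger class *upper* and the others *lower*. Call $j$ *early* if $\Sigma_j<\sqrt\delta n$. For early $j$ we replace $M_j$ by zero. Altogether this is a negligible change.

**Passing through the centres.** We need a kernel in which each centre has at most one edge going down. Put $c_j(v)=1$ on $R_j$. If $j$ is not early, put $c_j(v)=\pi_v([\Lambda-z_j,\Lambda])$ on $X\setminus(U\cup U'\cup Y)$. Put $c_j=0$ elsewhere.

Let $M_j'(w,v)$ be a maximum fractional matching on the edges $wv\in G$ with $w\in R_j$ and $v$ below $w$, subject to
$$\sum_vM_j'(w,v)\le1,\qquad\sum_wM_j'(w,v)\le c_j(v),\qquad M_j'(w,v)\le\frac{(1-\xi)c_j(v)-\sum_{i<j}\varphi_iM_i'(w,v)}{\xi n}.$$
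The numerators are nonnegative by induction.

Put $E_j=\Sigma_j+k_0$ if $j$ is early, and $E_j=\Sigma_j-c_j(X)+2\eta n\le\Sigma_j/50$ otherwise. Consider a cut, given by a set $I\subseteq R_j$ of first coordinates and a set $I'$ of second coordinates. By A3, the numerators from the $i$th highest vertex of $I$ to the complement of $I'$ sum to at least $x-i$, where
$$x=|I|-c_j(I')-E_j-\xi n.$$
Since $\sum_i(x-i)_+/(\xi n)\ge x-\xi n$, the matching has mass at least $|R_j|-E_j-2\xi n$.

For $u\in V_j$, let $\mathrm{low}(u)$ be $a_u$ plus the second marginal of $M_j+M_j'$ at $u$. For early $j$, instead put $\mathrm{low}=1$ on $X$. Then $\mathrm{low}\le1$, and
$$\sum_{u\in V_j}(1-\mathrm{low}(u))\le1.1(i_j+k_0).\tag{6}$$

**Vertex distributions.** We define factors $r_y(u)$, initially all 1, by three adjustments.

1. Suppose that some hub $h$ has $d_h>N/2$. On $U$, decrease the factors of its leaf children so that the factors of its stems sum to $N/2$. This is possible because it has at least $2d_h-N$ leaf children. Increase all other factors on $U$ equally, so that they too sum to $N/2$. They are then at most $1/\lambda$.
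2. Put $r_y(u)=0$ if $y$ is a stem whose parent is not adjacent to $u$ in $G$.
3. If $P_j$ is not lean, increase the factors of the non-stems at each $u$ equally, to restore $\sum_yr_y(u)=N$.

All factors are at most $K$, and by A2 they equal 1 on $R_j$. For $u\in V_j\setminus U'$, put
$$p_y(u)=\frac{\omega_jr_y(u)}N\cdot\begin{cases}1&y\text{ upper},\\ \mathrm{low}(u)&y\text{ lower}.\end{cases}$$
Spread the remaining mass of $p_y$ evenly over $U'$, using only neighbours of the parent if $y$ is a stem. Redefine $r_y$ on $U'$ so that the formula holds there too. The remaining mass is $(|U'|\pm K\kappa n)/N$, so the nonzero factors on $U'$ are $1\pm K\sqrt\kappa$.

Outside $U'$ the occupancy is at most $\omega_j$. Let $\omega_j\Theta$ be its total shortfall from $\omega_j$ on $V_j\setminus U'$. By (1), A2 and the choice of $k_0$, the occupancy is also at most $\omega_j$ on $U'$, provided that
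$$j-\Theta-k_0/40\ge j^4/n^3.\tag{7}$$

At most half of the non-hubs are lower. If $P_j$ is not lean, (6) therefore gives $\Theta\le0.6j$, and (7) holds. Here the factors matter only where $\mathrm{low}<1$ on $X$. They have no effect for early $j$, and an effect of at most $K(\kappa i_j+\eta n)$ otherwise.

If $P_j$ is lean, then $j>\eta n$ and $j-1=k_0+|J_0|+i_j$. Now (6) and A2 give
$$\Theta\le0.6i_j+2\sqrt{\eta_0}\,n+\sum_{i\in J_0}\big(1-(i/n)^2\big).$$
The left side of (7) is thus at least $\sum_{k_0<i<j}(i/n)^2-3\sqrt{\eta_0}\,n\ge j^3/(4n^2)$, and (7) holds again.

**Couplings.** Let $yz$ be an inner edge with $y$ upper. Begin with
$$\frac{\omega_j}N(M_j+M_j')(u,v)\min\{1,r_y(u)\}\min\{1,r_z(v)\},$$
restricted to the edges of $G$ that are not inside $F$. Let $\Delta_y$ and $\Delta_z$ be the amounts by which its marginals fall short of $p_y$ and $p_z$. These measures have equal mass, and entries at most $K/n$. They also have the following properties.

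- Both are at least $\nu/(4n)$ on all but $O(\gamma n)$ vertices of $F$, because we removed $F\times F$.
- Their mass on $Z\cup W$ is at most $K\kappa$, and $\Delta_z$ vanishes on $W$. Their mass on $U\cup U'\cup Y$ is $O(\sqrt\mu)$.
- If $j$ is not early, both are at most $K(\beta_u+\mathrm{bl}_j(u))/n$ at $u\in X$. Here $N\,\mathrm{bl}_j(u)$ is the number of stems whose parent is not adjacent to $u$.

For the last property, the first marginal of $M_j$ omits only positions in $[0,g_0+\delta n]$, and the decreases on $U'$ affect only positions within that distance of $B$. Both are covered by (4). The first adjustment decreases only the factors of leaves at hubs. Non-edges of $G$ at other vertices contribute $O(\gamma/(\delta n))$.

Call an edge of $G$ *permitted* if it joins $W$ to $F$, or if it lies in $X$ but not inside $U\cup Y$. We claim that $\Delta_y$ and $\Delta_z$ have a coupling on permitted edges bounded by $K\Delta_y(u)\Delta_z(v)$.

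Normalise them to probability measures $p$ and $p'$. By the max-flow min-cut theorem and symmetry, it suffices to consider sets with $p(I)\le p'(I')$ and $p(I)+p'(I')>1$, and to find permitted pairs in $I\times I'$ of product measure at least $p(I)/K$. The permitted neighbourhood of a vertex outside $Z\cup W$ has measure at least $0.9$, which suffices if such vertices carry half of $p(I)$. Otherwise $p(I)\le K\kappa$, and so $p'(I')\ge1-K\kappa$. It then suffices that every permitted neighbourhood has measure at least $\lambda\nu^2/100$, through $F$.

Adding this coupling defines $p_{yz}$. By B3, $\sum_j\mathrm{bl}_j(u)=O(\gamma n)$ for $u\notin Z$. So, summed over all these trees, the added couplings put load at most
$$K(\kappa\beta_u\beta_v+\sqrt\delta)\tag{8}$$
on an edge $uv$ in $X$.

### 6.4 The stars

Mix each weighting defined so far, with coefficient $\xi^3$, with the weighting given by the uniform distributions on $\{(u,v):uv,hu\in G\}$. Every nonzero vertex probability is now at least $\xi^4/n$, so the weightings are bounded in terms of $\xi$.

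Let $w\in W_1$. Before mixing, each $P_j$ with $j\in J\cap[k_w]$ put total load at most $\omega_j$ on the edges going down from $w$, and the other trees put none. After mixing, each such edge has load at most $1-\xi/2$, and those to $F$ have load at most $1/2$.

Consider the capacity left below $1-\zeta'$ on these edges. By A5, it exceeds $n_w$ by at most $\kappa n$, and by at least
$$\sum_{k_0<j\le k_w}(j/n)^4-O(\xi^3n)>0.$$
Weight the leaves of the star at $w$ so that they fill this capacity, except that the excess is left unused, spread evenly over the edges from $w$ to $F$. The occupancies of this star are at most $1-\zeta'$.

### 6.5 Correcting the errors

Let $\Phi(uv)$ be $1-\zeta'$ minus the current load for $uv\in G$, and zero for other pairs. By (2), $\sum\Phi=0$. Let $\hat\beta$ equal 0 on $W_1$, $\gamma$ on $Z$, and $\beta$ elsewhere. Ignoring pairs inside $W_1$, where $\Phi=0$, we have the following.

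- **D1** $\Phi(uv)\ge-\mu^{1/3}\beta_u\beta_v$ on $X$. Also $\Phi\ge0$ on edges meeting $W_1$, inside $U\cup Y$, or joining $Z$ to $X\setminus X^*$.
- **D2** $\sum_v|\Phi(uv)|\le\mu^{1/3}n$ for all $u$, and $\sum_v|\Phi(uv)|/(\hat\beta_u+\hat\beta_v)\le\mu^{1/3}n$ for $u\in X\setminus Z$.

To verify these, we list the sources of error.

- The error (5), the load (8) and all negligible changes satisfy the bounds, since $\delta\ll\psi$.
- The stems of the $P_j$ put load at most $a_v$ on $uv$, for $v\in U$ and $u\notin U\cup U'$. The excess on $U'$ is at most $K\sqrt\kappa$. These errors, and the shortfalls, sum to at most $K\sqrt\kappa n$ at each vertex, and $\beta_v\ge\lambda/2$.
- By B3 and the first adjustment in Section 6.3, an edge inside $U$ receives load at most $(1-\eta_0^4)/2$ from each end before mixing.
- Apart from negligible changes, the parts removed from the $M_j$ have an end in $F\cup U'\cup Z$, and have degree $O(\kappa n)$.
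- The deletions inside $U\cup Y$ and the shortfalls at $Z$ have degree at most $C\sqrt\mu n$. A vertex outside $Z$ meets at most $\gamma n$ edges to $Z$.
- At $W_1$, the only errors are shortfalls of $O(\kappa/\nu)$ on edges to $F$.

Put $E_0(u,v)=\Phi(uv)\hat\beta_u/(\hat\beta_u+\hat\beta_v)$ and $f(u)=\sum_vE_0(u,v)$. Then $\sum f=0$ and $f=0$ on $W_1$. Moreover, $|f(u)|\le\mu^{1/3}\beta_un$ on $X\setminus Z$, and $|f(u)|\le\sqrt\gamma n$ on $Z$.

We construct a flow in $G$ with net outflow $f$. First, each $u\in X$ sends $f(u)$ evenly to its neighbours in $F$. Then each vertex of $F$ shares what it received equally among $F$, spreading each share evenly over paths of length two in the nearly complete graph $G[F]$. Subtract this antisymmetric flow from $E_0$, and call the result $E$. Then
$$E(u,v)+E(v,u)=\Phi(uv),\qquad\sum_vE(u,v)=0.$$
The flow on $uv$ is at most $C\mu^{1/3}\beta_u\beta_v$, and is at most $\gamma^{1/3}$ if $uv$ meets $Z$.

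Let $e(u)$ be the sum of $e_h$ over the hubs $h$ of $\mathcal D$ with $hu\in G$. By B2, $e(u)\ge\alpha(u)\varepsilon^4n^2/2$. For each hub $h$ of $\mathcal D$, add
$$E(u,v)\,\mathbf 1[hu\in G]/e(u)$$
to $p_h(u,v)$. The first marginals do not change, and the total load on $uv$ increases by exactly $\Phi(uv)$.

The new entries are nonnegative by C2 and D1, where for $u\in Z$ we use that $E(u,v)\ge-\gamma^{1/4}$. By D2, the occupancies of $\mathcal D$ change by at most $C\mu^{1/3}$, which C2 allows. Nonzero marginals remain at least $\xi^5/n$, so the weightings are $(1/\zeta')$-bounded. ∎

## 7 Rounding: proof of Lemma 4.3

Choose $R$ with $1/n\ll1/R\ll\zeta$, and put $\vartheta=\lambda\zeta^4/10^4$. Implicit constants in this section may depend on $\zeta$, but not on $R$. We first assign edges to the hubs, then map the chunks with few defects, and finally repair the defects.

### 7.1 Edges at the hubs

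A *slot* is a pair $(T,u)$. An *option* is a pair $(h,u)$ with $hu\in G$, and it has weight
$$x_{h,u}=(1+\zeta/4)\sum_{y\text{ a stem of }h}p_y(u)+D^{-3}.$$
View this option as joining the edge $hu$ to the slot $(T,u)$, where $h\in T$. The weights form a fractional bipartite matching with all degrees at most $1-\zeta/2$.

Every edge, slot and option belongs to a *block*, the unordered pair of cells that it involves. Treat the blocks independently. With probability $\zeta/4$, declare a block *idle*. Otherwise choose a random matching in it with marginals $x_{h,u}/(1-\zeta/4)$.

Edges, slots and options are called *resources*. An option is *alive* if it is chosen. An edge or slot is alive if it is neither idle nor covered by the matching. Let $\pi_r$ be the probability that $r$ is alive.

From now on, the load of an edge counts only inner edges. The loads of a slot and an option are the occupancies from the corresponding non-stems and stems. Every resource $r$ has load at most $(1-\zeta/5)\pi_r$. Also $\pi_r\ge\zeta/3$ for edges and slots, and $\pi_r\ge D^{-3}$ for options.

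Whp, the following holds.

- **E** Take any tree $T$ and any three vertices, at most one of which has more than $3\gamma n$ non-neighbours in $X^*$. There are at least $2\vartheta n$ vertices $v\in X^*\setminus\mathrm{Forb}(T)$ for which $(T,v)$ is idle and $v$ is joined to all three by idle edges.

### 7.2 The nibble

Assign the chunks independently and uniformly to $R$ rounds. By Lemma 3.2, we may assume that each round has load at most $(1-\zeta/6)\pi_r/R$ on each resource $r$, and has at most $2n/R$ vertices of each tree. Fix this assignment before making the choices in Section 7.1. Kill all slots and options of $T$ at $\mathrm{Forb}(T)$.

Write $[y,u]$ for the resource needed to place $y$ at $u$. It is an option if $y$ is a stem, and a slot otherwise. After $i$ rounds, put
$$s_i=1-(1-\zeta/10)i/R,\qquad f(r)=\mathbf 1[r\text{ alive}]/(s_i\pi_r).$$
We maintain that each of the following sums is within $o(1)$ of its value when $f$ is replaced by 1:
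$$\sum_up_y(u)f[y,u],\qquad\sum_v\frac{p_{yz}(u,v)}{p_y(u)}f(uv)f[z,v],\tag{9}$$
$$\sum_{yz}p_{yz}(u,v)f[y,u]f[z,v],\qquad\frac1n\sum_y\deg(y)p_y(u)f[y,u].\tag{10}$$
In (9), $y$ is any non-hub of any tree $T$, the inner edge $yz$ has either direction, and $u\notin\mathrm{Forb}(T)$ satisfies $p_y(u)>0$. In (10), the sums range over the chunks of any one round.

Initially, the two resources in any term lie in different blocks. Group the terms by the cell of the summation vertex in (9), and by the cell of the tree in (10). The groups are independent, and each contributes at most $n^{-0.4}$. The forbidden vertices contribute $o(1)$. So the invariants hold whp at the start.

In round $i+1$, let $\tilde p_y$ be the normalisation of $p_y(u)f[y,u]$. By (9), the measure
$$(1-1/R)\,p_{yz}(u,v)f[y,u]f(uv)f[z,v]$$
has marginals $(1-1/R+o(1))\tilde p_y$ and $(1-1/R+o(1))\tilde p_z$. Complete it to a coupling by adding the normalised product of its deficits. Call transitions from the added part *void*.

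Map each chunk of the round independently, by the Markov chain with these couplings, and call the map $\phi$. Conditional on the earlier vertices, a non-stem has probability $O(1/n)$ of being mapped to any given vertex.

A chunk *hits* the resources $[y,\phi(y)]$ and the images of its non-void edges. By (9) and (10), an alive resource is hit with probability at most
$$\frac{1-\zeta/7}{Rs_i}\le1-\frac{s_{i+1}}{s_i}.$$
Kill all resources that are hit. Then kill resources by further independent trials, so that each survives the round with probability exactly $s_{i+1}/s_i$.

Consider the two resources in a term of (9) or (10). The expected number of chunks hitting both is $o(1)$. In (9), this is because one tree hits a given edge $O(D^3/n)$ times in expectation. In (10), after a chunk hits one of the resources, it hits the other with probability $O(1/D)$. The same estimates bound the sum over chunks of the products of the two hitting probabilities. So the two resources survive asymptotically independently, and each sum keeps its expectation up to $o(1)$.

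For concentration, apply Lemma 3.2(b) to the set of terms killed. A chunk or a trial kills terms of total weight $O(1/D)$, except possibly in the second sum of (9) when $z$ is a stem. In that case each step of a chunk kills weight $O(D^3/n)$ through its edge, with conditional expectation $O(1/n)$. The total is therefore $O(1/D)$ whp, and we may truncate on this event. Thus whp the invariants hold in all rounds.

Comparing the invariants before and after a round shows that:

- **F** The terms killed in one round make up a proportion $O(1/R)$ of each sum in (9) and (10), up to an additive $o(1)$.

By (10) and Lemma 3.2(a), whp the degrees of the tree vertices at each $u$, including hubs, sum to $(1-\zeta)d_G(u)+o(n)$.

### 7.3 Counting defects

Expose the chunks one at a time, parents first. Call $y$ *defective* if it is an exit, if $[y,\phi(y)]$ was hit earlier, or if its inner edge to its parent is void or has an image that was hit earlier. The non-defective vertices, with their parent edges, use distinct slots and edges, none of them idle.

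Define
$$\mathrm{risk}(z)=\sum_y(1-\vartheta)^{\mathrm{dist}(y,z)},$$
where $y$ ranges over the defective ancestors of $z$ in its chunk, including $z$ itself.

**Claim 7.1.** Whp, the total risk in each tree is $O(n/R)$. For each $u$, the total risk of the vertices $z$ such that $z$ or its parent is at $u$ is also $O(n/R)$.

*Proof.* A chunk contributes $O(n/D)$ to either quantity. By Lemma 3.2(a), it suffices to bound the sums of the expectations conditional on earlier chunks.

By F and (9), a non-exit is defective with probability $O(1/R)$, conditional on the earlier vertices. Repeats within its own chunk contribute only $O(1/D)$. By Lemma 3.1(3), the exits contribute risk $o(n)$ to each tree. This proves the first statement.

For the second, we consider three kinds of contribution. Suppose first that the defective vertex is a strict ancestor of the vertex at $u$. The latter is then a non-stem, and lands at $u$ with conditional probability $O(1/n)$. These contributions total $O(n/R)$ by the first part.

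Suppose next that the defective vertex is a child of the vertex at $u$. There are $O(n)$ such children. Each non-exit is defective with probability $O(1/R)$, and the expected number of exits among them is $o(n)$.

Finally, a defective vertex $y$ at $u$ contributes at most $\deg(y)$. By (9) and F, the probability that $y$ arrives at $u$ through a void transition, along a previously hit edge, or as a repeat within its chunk is $O(\tilde p_y(u)/R)$. By (10), these cases total $O(n/R)$. The case where $[y,u]$ was hit by an earlier chunk also totals $O(n/R)$, by F for the last sum in (10). Exits contribute $o(n)$. ∎

### 7.4 Repairing the defects

Fix such an outcome, and process the chunks one at a time, parents first. We *keep* a non-defective vertex $z$ at $\phi(z)$ if its parent is a hub or is kept. We also keep it if its parent has just been moved to a vertex joined to $\phi(z)$ by an unused idle edge, which we then use.

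Every other vertex is *moved*. Its new position is chosen uniformly among the $v\in X^*\setminus\mathrm{Forb}(T)$ whose slot is idle and unused, and which are joined by unused idle edges to its parent and to its hub child, if any.

Stop if any tree has used $n/\sqrt R$ idle slots, or any vertex has $n/\sqrt R$ used idle edges. Until then, E gives at least $\vartheta n$ choices for each move. Moreover, if $y$ and its parent are both moved, then E shows that any given non-defective child of $y$ is kept with conditional probability at least $\vartheta$. By considering the nearest defective ancestor, we get
$$\mathbb P(z\text{ is moved}\mid\text{earlier chunks})\le2\,\mathrm{risk}(z).$$

By Claim 7.1, we therefore expect $O(n/R)$ moves in each tree, and $O(n/R)$ changes to the edges originally at any vertex. In each tree, $\sum_z\deg(z)\,\mathrm{risk}(z)=O(n/R)$, and a moved vertex lands at $u$ with probability $O(1/n)$. So the expected total degree of the vertices moved to $u$ is also $O(n/R)$.

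By Lemma 3.2(a), whp all these bounds hold and the process never stops. The result is a packing in which each vertex $u$ has degree at least $(1-\zeta)d_G(u)-O(n/R)$ in $G$. ∎

## 8 The absorber: proof of Lemma 4.2

Choose a random set $S\subseteq X^*$ of size $\sigma n$, split into halves $S_1$ and $S_2$. In $G_1$, every vertex has at least $\lambda|S|/7$ neighbours in $S$, and each vertex of $X^*$ has at most $2\gamma|S|$ non-neighbours there.

For each $T\in\mathcal A$, choose a random set $R_T$ containing a proportion $\lambda/100$ of each of $S_1$, $S_2$ and $V^*\setminus S$. The greedy and random embeddings of $T$ below avoid $R_T$.

We build $A$ gradually. A vertex of $X^*\setminus S$ is *usable* if, when we start the current tree, it has $A$-degree at most $\gamma n$ and at most $\gamma|S|$ edges of $A$ to $S$. By counting edges, all but $\gamma n$ vertices of $X^*$ will always be usable. As $|T|\le|X^*|-\varepsilon n/4$, we can greedily embed on a usable vertex any tree vertex with at most three embedded neighbours, provided that these are on usable vertices. Together with the bounds below, this gives part (1) of the lemma.

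Delete the leaves at hubs and apply Lemma 3.5. This shows that each light tree has either $\varepsilon n/100$ disjoint bare paths of length 11, or $\varepsilon n/100$ leaves with non-hub parents. At least half of $\mathcal A$ is of one kind. The trees not needed below are embedded greedily in full, and added to $A$.

### 8.1 Bare paths

**Construction.** Choose a graph $\Gamma$ which joins each vertex outside $S$ to $5\zeta n$ vertices of $S$, with all degrees at most $\sqrt\zeta n$. Put $t=|S|/100$ and $N_7=\rho\tau n^2/4$. Choose $p$ so that
$$3tp+7N_7=e(G_1[S])+e(\Gamma)+\zeta n^2+O(n).$$
Then $15|S|\le p\le17|S|$.

Take $p$ disjoint random pairs $a_i,b_i$ in $X^*\setminus S$, and let $C_i$ be their common neighbourhood in $S$ in $G_1-\Gamma$. We may assume that $|C_i|\ge(1-5\gamma)|S|$, and that each vertex of $S$ lies in at least $(1-5\gamma)p$ of these sets. Put into $A$ the graphs $\Gamma$ and $G_1[S]$, and all edges from $a_i$ and $b_i$ to $C_i$.

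A *task* is a bare path whose ends are embedded and whose interior is not. Pair $i$ receives $3t$ tasks of length 3 and $|C_i|-3t$ tasks of length 2, all with ends $a_i,b_i$. To provide them, group the pairs into bundles of at most $t/10$. Give each bundle its own $|S|$ trees, each supplying at most one task to each pair. This uses $O(\sigma n)$ trees.

A further $\rho n/4$ trees each supply $\tau n$ tasks of length 7. Their ends are distinct within each tree, and are spread evenly over $S$. We may assume that any two vertices lie in $R_T$ for at least $\lambda^3\rho n$ of these trees.

Take each task from the middle of a bare path of length 11. Embed the rest of its tree greedily, and join it to the prescribed ends through usable vertices. Add these edges to $A$. The choice of $p$ gives part (2).

Let $O$ be the set of vertices whose degree in $\Gamma\cup G_1[S]$ differs in parity from their number of ends of tasks of length 7. It has even size.

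**Absorption.** Given $L$, extend each of its edges outside $S$ by two edges of $\Gamma$, to a path with distinct ends in $S$. Each vertex outside $S$ has an even number of remaining edges in $L\cup\Gamma$, and we pair these up. We obtain $O(\zeta n^2)$ paths of length 2 or 3, with $O(\sqrt\zeta n)$ ends at any vertex.

Give each path to an unused task of length 7, in a tree $T$ that avoids the path and has its interior in $R_T$. Complete this task using edges inside $S$. Then embed all other tasks of length 7 inside $S$. We choose new internal vertices greedily among those used fewer than $\sqrt\tau n$ times. Only $O(\sqrt\tau n)$ trees or vertices are excluded at any step by earlier choices, so this succeeds.

The remaining graph on $S$, including the edges of $L$ there, has even degrees, exactly $3tp$ edges, and minimum degree at least $0.95|S|$. Decompose it into triangles by Theorem 3.4, and assign $t$ triangles to each pair.

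Call a triangle *unhappy* at $i$ if it is not contained in $C_i$ or meets another triangle assigned to $i$. A given triangle would be unhappy at no more than $3|S|/2+15\gamma p\le p/5$ indices. At a given index, at most $(3t+5\gamma|S|)|S|/2\le tp/5$ triangles would be unhappy. So any unhappy triangle can be swapped with another so that both become happy. We may therefore assume that none is unhappy.

For each triangle $xyz$ assigned to $i$, take the paths
$$a_ixyb_i,\qquad a_iyzb_i,\qquad a_izxb_i.$$
For each other $x\in C_i$, take the path $a_ixb_i$. These paths cover exactly the remaining edges.

Match the paths to the tasks of the same length, one pair at a time. Within a bundle, each tree uses at most $t/5$ vertices of $S$, and each vertex is used by at most $t/5$ trees. Hence each path or task conflicts with at most $2t/5$ of its at least $3t$ possible partners. Hall's theorem gives the required matchings.

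### 8.2 Leaves

**Construction.** Take three families of $\rho n/6$ trees. The *outer* family has target $V^*\setminus S$, and the two *inner* families have targets $S_1$ and $S_2$.

In each tree choose a set $Q$ of non-hubs whose depths are congruent modulo 3, each having a proportion at least $\varepsilon/1000$ of leaves among its neighbours. These leaves are the *tasks*. Choose $Q$ so that there are $(1+o(1))\tau n$ tasks in an outer tree, and $(1+o(1))\sigma^{3/2}n$ in an inner tree.

Add to $Q$ the branch vertices of the subtree that it spans, and then every vertex with two neighbours in the resulting set. This gives a set $\bar Q$ of size at most $4|Q|$. Each component of $T-\bar Q$ has at most two neighbours in $\bar Q$, and each of its vertices has at most one.

Embed $\bar Q$, parents first, choosing uniformly among the admissible vertices. Vertices of $Q$ go to the target, and the others go to usable vertices. Next embed the other neighbours of $Q$, and then the rest of the tree, greedily on usable vertices. By A1, each neighbour of $Q$ has at least $\lambda n/10$ choices.

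Fix $q\in Q$, a target vertex $v$, and a vertex $u\ne v$. If the parent of $q$ lies in $\bar Q$, then neither it nor its own parent lies in $Q$, so it is chosen uniformly from all but $\lambda n/50$ vertices of $X^*$. It follows that the probability that $u\in R_T$ and $q$ is placed at $v$ is at least $\lambda^3/|\text{target}|$. Also, every conditional probability of placing $q$ at $v$ is at most $2/|\text{target}|$.

Each vertex of $Q$ has degree $O(n/D)$. By Lemma 3.2(a), whp the following hold.

- **G1** Each $v\notin S$ carries $O(\tau n)$ outer tasks. For each $u\ne v$, at least $\lambda^4\rho\tau n$ of them belong to trees with $u\in R_T$.
- **G2** Each $v\in S$ carries at most $\rho\sqrt\sigma n$ inner tasks. For each $u\ne v$, at least $\lambda^4\rho\sqrt\sigma n$ of them belong to trees with $u\in R_T$.
- **G3** For $1\le s\le5\zeta n$, any $s$ outer trees have fewer than $\lambda^5\rho\tau ns$ tasks at any $s$ vertices.

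For G3, the conditional expectations sum to $O(\zeta\tau ns)$. The failure probability is $e^{-\Omega(sD)}$, which allows a union bound. As in G1 and G2, the parents of tasks at any vertex have total degree $O(\sqrt\sigma n/\varepsilon)$.

Move each outer task to a vertex of $S$, greedily, so that no vertex receives more than $\sqrt\tau n$ of them. Let $B=G_1[S_1,S_2]$. Choose integers $t_x$, $x\in S$, which differ by at most 1 and sum to $e(B)+\lfloor\zeta n^2\rfloor$. Thus $t_x=(1+O(\gamma))|S|/4$.

At each $x\in S$, remove $t_x$ randomly chosen inner tasks from the embedding, and call them *pending*. By G2, whp at least $\lambda^5|S|$ of them belong to trees with $u\in R_T$, for each $u\ne x$. Let $A$ consist of $B$ and all embedded edges, and put $O=\emptyset$. Then part (2) holds.

**Absorption.** Given $L$, orient its edges outside $S$ arbitrarily. For each head $u$ in turn, we cover each edge $vu$ by moving to $u$ an outer task at $v$ that has not yet been used in this way. We need distinct trees, each with $u\in R_T$. Each $v$ loses at most $5\zeta n$ tasks altogether, so G1 and G3 give Hall's condition. Each move releases an edge meeting $S$.

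Next consider the released edges, together with the edges of $L$ that meet $S$ but do not join $S_1$ to $S_2$. Orient them with their tails in $S$. Every out-degree is at most $2\sqrt\tau n$. Cover these edges in the same way, using pending tasks. Each tail always has at least $\lambda^5|S|/2$ suitable tasks, while a tree has at most $2\sigma^{3/2}n$ tasks in total. So Hall's condition holds again.

It remains to cover $B'=B\cup L[S_1,S_2]$. Let $t_x'$ be the number of tasks still pending at $x$. These numbers sum to $e(B')$, and each is within $1\%$ of $|S|/4$.

If $I\subseteq S$ and $|I|\le|S|/2$, then $I$ spans at most $|I||S|/8$ edges of $B'$, and meets at least $|I||S|/3$. Applying this to $I$ or to its complement gives $e(B'[I])\le\sum_{x\in I}t_x'$ for every $I\subseteq S$. By Hall's theorem, $B'$ has an orientation with out-degrees $t_x'$.

Form a bipartite multigraph between the inner trees and $S$, with one edge $Tx$ for each task of $T$ pending at $x$. Give this edge the out-neighbourhood of $x$ as its list. The list has size $t_x'$, which is at least the degree of either end, so Theorem 3.3 gives a proper colouring.

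Embed each task at its colour. An inner tree has so far used no vertex of the half opposite its target, so each tree is embedded injectively. Every edge of $B'$ is used exactly once. ∎
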